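# Quantum annealing needs exponential time on random k-SAT and p-spin glasses for large fixed k and p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that transverse-field quantum annealing needs exponential time on random $k$-SAT at every clause density $\alpha\ge 3000\cdot 2^k/k$. This holds for all monotone schedules, adiabatic or not, even if they depend on the instance. For large $k$ the range includes densities at which a classical algorithm succeeds in polynomial time. An analogous result holds for random $k$-XORSAT. For the Ising $p$-spin glass, annealing for time $e^{cN}$ reaches an objective value of at most $16N/\sqrt p$, whereas one round of a classical threshold rule reaches order $N\sqrt{\ln p/p}$. We also prove the predicted first-order quantum phase transition, with an exponentially small gap, in these models. For the $p$-spin glass this holds for every $p\ge32$. The proofs turn the peeling principle of Manai and Warzel into a dynamical barrier.

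## 1. Introduction

### 1.1 The problem

Let $Q=\{-1,1\}^N$, and let $\sigma^i$ be $\sigma$ with coordinate $i$ flipped. On $\ell^2(Q)$ put $(X_i\psi)(\sigma)=\psi(\sigma^i)$ and $X=\sum_iX_i$. Let $|+\rangle$ be the constant unit vector.

Let $W:Q\to\mathbb R$ be an objective to be maximized, normalized to have mean zero on $Q$. We identify $W$ with a multiplication operator and set
$$H(s)=-(1-s)X-sW .$$
A *schedule* of duration $\tau$ is any nondecreasing function $s:[0,\tau]\to[0,1]$. Jumps and pauses are allowed. *Quantum annealing* [1, 2] solves
$$i\dot\psi=H(s(t))\psi,\qquad \psi(0)=|+\rangle,$$
and outputs $\sigma$ with probability $|\psi(\tau,\sigma)|^2$. The quantum adiabatic algorithm is the case of a slow schedule.

Farhi et al. [2] raised the possibility that this procedure solves hard random instances of NP-complete problems in polynomial time. Jörg, Krzakala, Kurchan and Maggs [3] and Jörg, Krzakala, Semerjian and Zamponi [4] predicted the opposite for $p$-spin glasses and random satisfiability problems. They predicted a first-order quantum phase transition, an exponentially small gap, and an exponential running time. We prove all three when the interaction order is a sufficiently large constant.

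### 1.2 Previous results

The predictions rest on replica and cavity calculations, perturbation theory and simulation [3–7]. The rigorous results known to us are of three kinds.

* **Constructed or unstructured objectives.** Exponential lower bounds hold for specially designed objectives [8], and for randomly scrambled objectives or a rank-one driver [9].
* **Infinite interaction order.** In the random energy model ($p=\infty$), the exponentially small gap was proved by Adame and Warzel [10] and the first-order transition by Manai and Warzel [11]. Hierarchical versions are treated in [12]. Kouraich, Manai and Warzel [13] proved that the quantum $p$-spin free energy converges to that of this model as $p\to\infty$. This does not imply a transition at any finite $p$.
* **Short times.** On random instances of fixed interaction order, locality and overlap-gap arguments obstruct quantum circuits and evolutions of constant or at most logarithmic depth [14–17]. For recent numerical evidence beyond that range, see [18].

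We know of no earlier superpolynomial lower bound for transverse-field annealing on any of the ensembles below. A small gap alone would not give one, because the evolution need not follow the ground state.

### 1.3 New results

Throughout, "whp" means with probability tending to one over the instance as $N\to\infty$, with all other parameters fixed.

**Sparse models.** Take $M=\lfloor\alpha N\rfloor$ independent constraints, each on a uniformly random set of $k\ge3$ distinct variables. In $k$-SAT a constraint is a clause with uniform signs. In $k$-XORSAT it is a parity equation with a uniform right side. Let $U(\sigma)$ count the violated constraints, and let $W=\bar U-U$, where $\bar U$ is the mean of $U$ on $Q$. Put
$$a=2^{-k}\alpha\quad(k\text{-SAT}),\qquad a=\alpha/2\quad(k\text{-XORSAT}).$$
Thus $aN-1\le\bar U\le aN$, and a random guess violates about $aN$ constraints.

**Theorem 1.** *In either sparse model there is $c=c(k,\alpha)>0$ such that the following holds whp. For every schedule with $\tau\le e^{cN}$, the output satisfies*
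$$U(\sigma)\ge\Big(1-\frac{52}{\sqrt{ka}}\Big)aN$$
*with probability at least $1-e^{-cN}$. In particular, $U(\sigma)\ge aN/20$ with this probability if $ka\ge3000$.*

For $k$-SAT the last condition is $\alpha\ge3000\cdot2^k/k$. The formula is whp satisfiable up to $\alpha=2^k\ln2-O(k)$ [19]. Coja-Oghlan's polynomial-time algorithm whp finds a solution up to $\alpha=(1-o_k(1))2^k\ln k/k$ [20]. So annealing already fails at a density smaller than the classical algorithmic range by a factor of order $\ln k$. Repeating it $e^{cN/2}$ times, with adaptively chosen schedules, does not help.

**The $p$-spin glass.** For $p\ge3$ and independent standard Gaussians $g_I$, let
$$W(\sigma)=\sqrt{\frac{p!}{N^{p-1}}}\sum_{|I|=p}g_I\prod_{i\in I}\sigma_i .$$

**Theorem 2.** *There is $c=c(p)>0$ such that the following holds whp. For every schedule with $\tau\le e^{cN}$, the output satisfies $W(\sigma)\le16N/\sqrt p$ with probability at least $1-e^{-c\sqrt N}$.*

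For comparison, $\max W\ge1.15N$ whp when $p\ge32$ (Lemma 5). Annealing therefore misses the optimum by an extensive amount for $p\ge200$, and its approximation ratio tends to zero as $p\to\infty$. A one-round classical algorithm beats it by a factor of order $\sqrt{\ln p}$ (Proposition 6).

**The phase transition.** For $\Gamma>0$, let $m(\Gamma)$ be the expectation of $X/N$ in the unique ground state of $-W-\Gamma X$.

**Theorem 3.** *Consider the $p$-spin glass with $p\ge32$, or a sparse model with $ka\ge3000$ at a density where it is whp satisfiable. There are constants $c>0$ and $m_1<m_2$ such that whp some $\Gamma_N\in[c,1/c]$ has the following properties.*

1. *The two lowest eigenvalues of $-W-\Gamma_NX$ differ by at most $e^{-cN}$.*
2. *We have $m(\Gamma)\le m_1$ for $0<\Gamma\le\Gamma_N-e^{-cN}$, and $m(\Gamma)\ge m_2$ for $\Gamma\ge\Gamma_N+e^{-cN}$.*

*For the $p$-spin glass one can take $m_1\to0$ and $m_2\to1$ as $p\to\infty$.*

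**Scope.** The constants are not optimized. Theorem 1 excludes solving satisfiable instances only when $k$ is at least several thousand, and the comparisons involving $\ln k$ and $\ln p$ are asymptotic. We do not settle small cases such as 3-SAT. Nor do we treat non-monotone protocols such as QAOA, other drivers, or coupling to a bath.

### 1.4 Method

The peeling principle of [11, 12] splits off the set of configurations with an extensively good objective value. The transverse field is weak on this set, so the system must choose between the field and the objective. In [12] the weakness follows from independence, which breaks the set into clusters of bounded size.

At fixed interaction order the clusters are not bounded. We show instead, using local fields, that $X$ is at most $\mu N$ on $\{W>vN\}$, where $\mu<1$ and $v$ is small. The level $W\approx vN$ then acts as an energy barrier. It confines the annealer for an exponentially long time, until the field has dropped to order $v$. Switching off the remaining field can gain only $O(vN)$.

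This picture of a metastable paramagnet was developed for mean-field ferromagnets by Bapst and Semerjian [21]. Monotonicity of the mean energy under monotone schedules is due to Callison et al. [22]. We need a version with exponential tails, which we obtain by imaginary-time conjugation in the style of Arad, Kuwahara and Landau [23].

## 2. Two deterministic theorems

Define the local fields
$$h_i(\sigma)=\tfrac12\big(W(\sigma)-W(\sigma^i)\big),\qquad\text{so that}\quad h_i(\sigma^i)=-h_i(\sigma).$$
Write $\operatorname{ad}_KZ=[K,Z]$. For $L,\Lambda\ge1$, $v>0$ and $0<\mu<1$, consider three conditions on a mean-zero objective $W$.

* **(G)** $\sum_ih_i(\sigma)^2\le L^2N$ for all $\sigma$.
* **(C)** $\|\operatorname{ad}_K^{\,j}Z\|\le j!\,\Lambda^jN$ for all $j\ge1$, $Z\in\{X,W\}$ and $K=xX+yW$ with real $x,y$ and $|x|+|y|\le1$.
* **(P)** $\langle\phi,X\phi\rangle\le\mu N\|\phi\|^2$ for all $\phi$ supported in $\{W>vN\}$.

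Condition (P) is the peeling estimate. The other two are regularity conditions.

**Theorem A.** *Given $L,v,\mu$ and $\varepsilon>0$, there are $c>0$ and $N_0$ with the following property. Suppose $N\ge N_0$ and (G), (C), (P) hold with $\Lambda\le N^{2/3}$. Then for every schedule with $\tau\le e^{cN}$, the output satisfies*
$$\Pr\Big[W(\sigma)\ge\Big(v+\frac{2v}{1-\mu}+\varepsilon\Big)N\Big]\le e^{-cN/\Lambda}.$$

**Theorem B.** *Given $L,v,\mu$, $\varepsilon>0$ and $w>0$ with $\mu+v/w<1$, there are $c>0$ and $N_0$ with the following property. Suppose $N\ge N_0$, (G) and (P) hold, and $\max W\ge wN$. Then some $\Gamma_N\in[c,1/c]$ satisfies conclusions 1 and 2 of Theorem 3 with*
$$m_1=\mu+\varepsilon,\qquad m_2=1-v/w-\varepsilon .$$

In Sections 3–5, $\eta\in(0,1/2]$ is a small constant and $N$ is large. The constants $C,c,c_1$ do not depend on $N$, $\Lambda$ or the schedule. We put $D=N-X\ge0$.

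## 3. The barrier

**Lemma 1.** *Under (G), with $d$ the Hamming distance,*
$$\|W\|\le LN,\qquad |W(\sigma)-W(\sigma')|\le2L\sqrt{N\,d(\sigma,\sigma')},\qquad W+\eta N+\frac{L^2}{2\eta}D\ge0 .$$

*Proof.* Extend $W$ multilinearly to $[-1,1]^N$. Then $W(0)=0$, and $\partial_iW(\sigma)=\sigma_ih_i(\sigma)$ at the vertices. The gradient at any point is a convex combination of the gradients at the vertices, so its norm is at most $L\sqrt N$. This gives the first two bounds.

For the third, put $G_i(\sigma)=\sigma_i\int_0^1\partial_iW(t\sigma)\,dt$. Then $W=\sum_iG_i$ and $\sum_iG_i^2\le L^2N$. Also $G_i$ anticommutes with $X_i$. With the projection $D_i=(1-X_i)/2$, this means $G_i=D_iG_i+G_iD_i$. For a unit vector $\psi$, Cauchy–Schwarz gives
$$|\langle\psi,W\psi\rangle|\le2\sum_i\|D_i\psi\|\,\|G_i\psi\|\le L\sqrt{2N\langle\psi,D\psi\rangle}\le\eta N+\frac{L^2}{2\eta}\langle\psi,D\psi\rangle.\qquad\square$$

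Let $P$ be the projection onto $\{W>(v+\eta/2)N\}$. Let $\Pi_s$ be the spectral projection of $-H(s)$ onto the eigenvalues that are at least
$$\big((1-s)\mu+sv+2\eta\big)N .$$
The next lemma says that $P$ is almost conserved on the range of $\Pi_s$.

**Lemma 2.** *Under (G) and (P) there is $c_1>0$ such that, for all $s\in[0,1]$,*
$$\|[H(s),P]\,\Pi_s\|\le e^{-c_1N},\qquad \|P|+\rangle\|\le e^{-c_1N}.$$

*Proof.* Let $\partial$ be the set of endpoints of edges joining $\{W>(v+\eta/2)N\}$ to its complement. Put $j=\lfloor\eta^2N/(20L^2)\rfloor$. A vertex $\sigma$ within distance $j$ of $\partial$ is within distance $j+1$ of both ends of such an edge. By Lemma 1,
$$|W(\sigma)-(v+\eta/2)N|\le2L\sqrt{N(j+1)}<\eta N/2 .$$
So $\sigma$ lies in the shell $\Sigma=\{vN<W<(v+\eta)N\}$.

Put $A=LN-H(s)\ge0$ and $b=L+(1-s)\mu+sv+\eta$. By (P),
$$0\le1_\Sigma A1_\Sigma\le bN,$$
whereas $A\ge(b+\eta)N$ on the range of $\Pi_s$.

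The operator $A$ moves supports by at most one step. Hence $A^j\phi=(1_\Sigma A1_\Sigma)^j\phi$ for $\phi$ supported in $\partial$, and
$$\big((b+\eta)N\big)^j\|\Pi_s\phi\|\le\|A^j\phi\|\le(bN)^j\|\phi\|.$$
Thus $\|1_\partial\Pi_s\|\le(b/(b+\eta))^j$. This is exponentially small uniformly in $s$, because $b\le L+v+2$. The first claim follows, since $[H(s),P]=[H(s),P]1_\partial$ and $\|[H(s),P]\|\le2N$.

For the second claim, repeat the argument with $A=X+N$, $\Sigma=\{W>vN\}$ and $\phi$ in the range of $P$. Now $0\le 1_\Sigma A1_\Sigma\le(1+\mu)N$ and $A|+\rangle=2N|+\rangle$. Hence $\|P|+\rangle\|\le((1+\mu)/2)^j$. $\square$

## 4. Proof of Theorem A

Every schedule is an $L^1$ limit of nondecreasing step functions, and the final state depends continuously on the schedule in $L^1$. Our bounds will not depend on the number of steps, so it suffices to treat step functions.

We view such an evolution as a path of pairs $(s,\psi)$ from $(0,|+\rangle)$ to $(1,\psi(\tau))$. The path consists of finitely many pieces of two types.

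* In a *hold*, $s$ is fixed and $\psi$ evolves under $H(s)$.
* In a *move*, $\psi$ is fixed and $s$ increases continuously.

The holds have total duration $\tau$, and the moves have total length $1$.

### 4.1 Energy monotonicity with exponential tails

For $\kappa\ge1$ let
$$\mathcal K=\{xX+yW+z:\ x,y,z\in\mathbb R,\ |x|+|y|\le\kappa\},\qquad\lambda=\frac{\eta}{4\kappa^2\Lambda}.$$
Summing the commutator series using (C) gives, for $K\in\mathcal K$, $|u|\le\lambda$ and $Z\in\{X,W\}$,
$$\|e^{uK}Ze^{-uK}-Z\|\le N\sum_{j\ge1}(|u|\kappa\Lambda)^j\le2|u|\kappa\Lambda N.\tag{1}$$

**Lemma 3.** *Let $K_0\ge K_1$ belong to $\mathcal K$, and put $K_r=(1-r)K_0+rK_1$ for $0\le r\le1$.*

*(a) The operator $e^{-\lambda\eta Nr}e^{2\lambda K_r}$ is nonincreasing in $r$.*

*(b) Suppose that on part of the path $K(s)=K_{r(s)}$, where $r(s)$ is nondecreasing and $K(s)$ commutes with $H(s)$. Then, for any vector $\psi$ evolved along that part, $\|e^{\lambda K(s)}\psi\|$ grows by a factor of at most $e^{\lambda\eta N/2}$.*

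*Proof.* Let $\Delta=K_1-K_0\le0$. Duhamel's formula gives
$$\frac d{dr}e^{2\lambda K_r}=e^{\lambda K_r}\Big(\int_{-\lambda}^{\lambda}e^{uK_r}\Delta e^{-uK_r}\,du\Big)e^{\lambda K_r}.$$
The integral is self-adjoint. The coefficients of $X$ and $W$ in $\Delta$ have absolute sum at most $2\kappa$. By (1), the integral differs from $2\lambda\Delta\le0$ by at most $4\kappa^2\Lambda\lambda^2N=\lambda\eta N$ in norm. This proves (a).

For (b), the norm is constant during holds, and (a) controls it during moves. $\square$

Now fix $\eta<(1-\mu)/7$ and put
$$\delta=\frac{2\eta}{L^2}\le1,\qquad s_*=\frac{1-\mu-7\eta}{1-\mu+v},\qquad\Gamma_*=\frac{1-s_*}{s_*}=\frac{v+7\eta}{1-\mu-7\eta}.$$
Take $\eta$ so small that $2\Gamma_*+3\eta\le2v/(1-\mu)+\varepsilon$. Set $\kappa=\max\{1/\delta,\,1+\Gamma_*\}$.

### 4.2 The state keeps the energy of the paramagnet

By Lemma 1, $B=W+\eta N+(1+1/\delta)D\ge0$. Define
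$$K(s)=\frac{H(s)+(1-s)N-s\eta N}{s+\delta}=\frac D\delta-\frac{s}{s+\delta}\,B.\tag{2}$$
These operators lie in $\mathcal K$, decrease along a line segment, and commute with $H(s)$. Moreover $K(0)|+\rangle=0$.

Put $Y(s)=\lambda(K(s)-\eta N)$. Lemma 3(b) shows that, everywhere on the path,
$$\|e^{Y(s)}\psi\|\le e^{-\lambda\eta N/2}.\tag{3}$$

### 4.3 The state does not cross the barrier before $s_*$

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Along the path put $\phi=\chi(Y(s))\psi$. Initially $\phi=|+\rangle$.

The function $\zeta(y)=(1-\chi(y))e^{-y}$ is a Schwartz function with values in $[0,1]$, and $1-\chi(Y)=\zeta(Y)e^Y$. By (3),
$$\|\psi-\phi\|\le e^{-\lambda\eta N/2}.\tag{4}$$
We bound the growth of $\|P\phi\|$ on each type of piece.

*Moves.* Here $Y'=-\lambda\delta(s+\delta)^{-2}B$ has norm at most $CN$. The Fourier representation of $\zeta$ gives $\|\partial_s\zeta(Y)\|\le C\|Y'\|$. Also
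$$\partial_se^{Y}=\Big(\int_0^1e^{uY}Y'e^{-uY}\,du\Big)e^Y,$$
and the integral has norm at most $CN$ by (1). Differentiating $\zeta(Y)e^Y\psi$ and using (3), we obtain
$$\|\partial_s\phi\|\le CNe^{-\lambda\eta N/2}.\tag{5}$$

*Holds with $s\le s_*$.* The vector $\phi$ lies in the spectral subspace where $K(s)\le\eta N+1/\lambda$. This bound is at most $2\eta N$, because $\Lambda\le N^{2/3}$. By (2) and $s+\delta\le2$, on this subspace
$$-H(s)\ge(1-s-5\eta)N\ge\big((1-s)\mu+sv+2\eta\big)N.$$
The last inequality is equivalent to $s\le s_*$. Thus $\phi=\Pi_s\phi$.

During the hold, $i\dot\phi=H(s)\phi$. Lemma 2 therefore gives
$$\Big\|\frac d{dt}\,e^{itH(s)}P\phi\Big\|=\|[H(s),P]\phi\|\le e^{-c_1N}.\tag{6}$$

Let $\psi_*$ be the state when the path first reaches $s_*$. Combining (4)–(6) with the bound on $\|P|+\rangle\|$ yields
$$\|P\psi_*\|\le(1+\tau)e^{-c_1N}+CNe^{-\lambda\eta N/2}.\tag{7}$$

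### 4.4 Little can be gained after $s_*$

The vector $\xi=(1-P)\psi_*$ is supported in $\{W\le(v+\eta)N\}$. For $s\in[s_*,1]$ put
$$\widetilde K(s)=W+\frac{1-s}{s}(X+N).$$
Apply Lemma 3(a) to the pair $W+2\Gamma_*N\ge\widetilde K(s_*)$. This gives
$$\|e^{\lambda\widetilde K(s_*)}\xi\|\le e^{\lambda\eta N/2}\,e^{\lambda(v+\eta+2\Gamma_*)N}.$$

The operators $\widetilde K(s)\in\mathcal K$ commute with $H(s)$ and decrease along a line segment to $\widetilde K(1)=W$. Let $\xi'$ be the result of evolving $\xi$ along the rest of the path. Lemma 3(b) gives
$$\|e^{\lambda W}\xi'\|\le e^{\lambda(v+2\Gamma_*+2\eta)N}.$$
So the part of $\xi'$ on $\{W\ge(v+2\Gamma_*+3\eta)N\}$ has norm at most $e^{-\lambda\eta N}$.

By unitarity, $\|\psi(\tau)-\xi'\|=\|P\psi_*\|$. By (7), the probability in Theorem A is therefore at most
$$\Big((1+\tau)e^{-c_1N}+CNe^{-\eta^2N/(8\kappa^2\Lambda)}\Big)^2.$$
Since $N/\Lambda\ge N^{1/3}$, this is at most $e^{-cN/\Lambda}$ when $c$ is small, $N$ is large and $\tau\le e^{cN}$. $\square$

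## 5. Proof of Theorem B

Put $\rho=1-\mu-v/w>0$ and choose
$$\eta\le\min\Big\{\frac12,\ \frac{\rho w}{2(1+w)},\ \frac{\varepsilon w}2\Big\}.$$
Then $w-v-\eta>0$.

Let $NE(s)$ be the largest eigenvalue of $-H(s)$. For $s<1$, the Perron–Frobenius theorem gives a unique positive unit eigenvector $\Omega_s$, which is continuous in $s$. Testing with $|+\rangle$ and with a maximizer of $W$ gives
$$E(s)\ge\max\{1-s,\,sw\}\ge\frac w{1+w}.$$
It follows that $(1-s)\mu+sv\le(1-\rho)E(s)\le E(s)-2\eta$. Hence $\Omega_s=\Pi_s\Omega_s$ for every $s<1$.

**The crossing point.** Let $\pi(s)=\|P\Omega_s\|^2$. By Lemma 2, $\pi(0)<1/2$. With $w_{\max}=\max W/N\ge w$,
$$sw_{\max}\le E(s)\le1-s+s\big[\pi(s)w_{\max}+(1-\pi(s))(v+\eta)\big].$$
Consequently
$$(1-\pi(s))(w-v-\eta)\le\frac{1-s}s,$$
so $\pi(s)\to1$ as $s\to1$. Choose $s_N$ with $\pi(s_N)=1/2$, and put $\Gamma_N=(1-s_N)/s_N$. The last display gives $\Gamma_N\ge(w-v-\eta)/2$.

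The vectors
$$\phi_+=\sqrt2\,P\Omega_{s_N},\qquad\phi_-=\sqrt2\,(1-P)\Omega_{s_N}$$
are orthonormal. By Lemma 2,
$$\|(H(s_N)+NE(s_N))\phi_\pm\|\le\sqrt2\,e^{-c_1N}.$$
Applying (P) to $\phi_+$ gives
$$1-s_N\le E(s_N)\le(1-s_N)\mu+s_NL+o(1).$$
Thus $s_N$ is bounded below, and $\Gamma_N$ is bounded above.

Let $N\mathcal E(\Gamma)$ be the largest eigenvalue of $W+\Gamma X$. Dividing by $s_N$, we obtain for a suitable $c>0$
$$\|(W+\Gamma_NX-N\mathcal E(\Gamma_N))\phi_\pm\|\le e^{-2cN}.\tag{8}$$

**The gap.** The unit vector $(\phi_+-\phi_-)/\sqrt2$ is orthogonal to $\Omega_{s_N}$. Conclusion 1 follows from (8) and the variational principle. If $W(-\sigma)=W(\sigma)$, both vectors are even, so the small gap occurs within the symmetry sector of the evolution.

**The jump.** Put $m_\pm=\langle\phi_\pm,X\phi_\pm\rangle/N$. By (P), $m_+\le\mu$. By (8),
$$\max\{\Gamma_N,w\}\le\mathcal E(\Gamma_N)\le v+\eta+\Gamma_Nm_-+o(1).$$
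Hence $m_-\ge1-(v+\eta)/w-o(1)$.

For any $\Gamma>0$, the variational principle gives
$$\mathcal E(\Gamma)\ge\mathcal E(\Gamma_N)+(\Gamma-\Gamma_N)m_\pm-e^{-2cN},\qquad\mathcal E(\Gamma_N)\ge\mathcal E(\Gamma)+(\Gamma_N-\Gamma)m(\Gamma).$$
Adding these inequalities gives
$$(\Gamma-\Gamma_N)\big(m(\Gamma)-m_\pm\big)\ge-e^{-2cN}.$$
Use $m_+$ when $\Gamma\le\Gamma_N-e^{-cN}$, and $m_-$ when $\Gamma\ge\Gamma_N+e^{-cN}$. This proves conclusion 2. $\square$

## 6. Peeling by local fields

We verify (P) with the following Schur test.

**Lemma 4.** *If $f:\mathbb R\to(0,\infty)$ satisfies $f(h)f(-h)\ge1$ for all $h$, then $X\le\sum_if(h_i)$ as operators.*

*Proof.* Since $h_i(\sigma^i)=-h_i(\sigma)$,
$$2|\phi(\sigma)\phi(\sigma^i)|\le f(h_i(\sigma))|\phi(\sigma)|^2+f(h_i(\sigma^i))|\phi(\sigma^i)|^2.$$
Sum over all edges of the cube. $\square$

Take $f=3$ on $(-\infty,0]$ and $f=1/3$ on $(0,\infty)$. Then (P) holds with $\mu=3/5$ provided that
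$$\#\{i:h_i(\sigma)\le0\}\le N/10\qquad\text{whenever }W(\sigma)>vN.\tag{9}$$

## 7. Random k-SAT and k-XORSAT

### 7.1 Condition (P)

We prove that (9) holds whp with $v=8.5\sqrt{a/k}$.

Let $\nu=\lceil N/10\rceil/N$. If (9) fails, there are a configuration $\sigma$ and a set $S$ of $\nu N$ variables such that
$$W(\sigma)>vN,\qquad\sum_{i\in S}h_i(\sigma)\le0.\tag{10}$$
For large $N$ there are $2^N\binom N{\nu N}\le e^{1.02N}$ pairs $(\sigma,S)$. It suffices to show that (10) has probability at most $e^{-1.03N}$ for each fixed pair.

For a constraint $\gamma$, let $n_\gamma$ be the number of its variables in $S$. Hoeffding's bound for sampling without replacement [24] gives
$$\mathbb E\,e^{t(n_\gamma-k\nu)}\le e^{kt^2/8}\qquad(t\in\mathbb R).\tag{11}$$

**$k$-SAT.** For $t>0$ define independent random variables
$$Z_\gamma=\begin{cases}tn_\gamma-k(t\nu+t^2/8)&\text{if $\sigma$ violates $\gamma$},\\-t&\text{if $\gamma$ has exactly one true literal, and its variable is in $S$},\\0&\text{otherwise.}\end{cases}$$
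Violation is independent of the variable set of $\gamma$, and the second case has probability $k2^{-k}\nu$. By (11),
$$\mathbb E\,e^{Z_\gamma}\le1+k2^{-k}\nu(e^{-t}-1)\le\exp\big(k2^{-k}\nu(-t+t^2/2)\big).$$

The quantity $2h_i=U(\sigma^i)-U(\sigma)$ is the number of clauses whose only true literal is on $i$, minus the number of violated clauses containing $i$. So on the event (10),
$$\sum_\gamma Z_\gamma=-2t\sum_{i\in S}h_i-k(t\nu+t^2/8)U\ \ge\ -k(t\nu+t^2/8)(2^{-k}M-vN).$$
By Markov's inequality, (10) has probability at most
$$\exp\Big(kN\big[at^2(\tfrac18+\tfrac\nu2)-t\nu v\big]\Big).$$
Take $t=2v/(7a)$. Since $\nu\to1/10$, the bound becomes $\exp(-N[kv^2/(70a)-o(1)])$. Finally, $kv^2/(70a)=72.25/70>1.03$.

**$k$-XORSAT.** Let $\epsilon_\gamma=1$ if $\sigma$ satisfies $\gamma$, and $\epsilon_\gamma=-1$ otherwise. These signs are uniform and independent of the variable sets. We have $W=\frac12\sum_\gamma\epsilon_\gamma$ and $h_i=\frac12\sum_{\gamma\ni i}\epsilon_\gamma$. So (10) implies
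$$\sum_\gamma\epsilon_\gamma(n_\gamma-k\nu)\le-2k\nu vN.$$
Each summand satisfies the moment bound (11). The probability is therefore at most $\exp(-8k\nu^2v^2N/\alpha)\le e^{-2N}$.

### 7.2 Conditions (G) and (C)

Join two constraints if they share a variable. Let $T_r$ be the number of connected sets of $r$ constraints. We claim that there is $\beta=\beta(k,\alpha)$ such that whp
$$T_r\le N(2\beta)^r\qquad\text{for all }r\ge1.\tag{12}$$

A given tree on $r$ constraint labels is present with probability at most $(k^2/N)^{r-1}$, as one sees by removing leaves. By Cayley's formula,
$$\mathbb E\,T_r\le\binom Mr r^{r-2}(k^2/N)^{r-1}\le N\beta^r,\qquad\beta=\max\{1,e\alpha k^2\}.$$
Hence the $r$-th inequality in (12) fails with probability at most $2^{-r}$.

Connectedness events for disjoint sets of labels are independent, and two intersecting connected sets have a connected union. So for fixed $r$,
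$$\operatorname{Var}T_r\le\sum_{l<2r}4^l\,\mathbb E\,T_l=O(N).$$
By Chebyshev's inequality, the $r$-th failure probability tends to zero for each fixed $r$. Dominated convergence now proves (12). Assume (12) from here on.

If $d_i$ is the degree of variable $i$, then
$$\sum_ih_i^2\le\sum_id_i^2\le kM+2kT_2.$$
This gives (G) with $L=L(k,\alpha)$.

For (C), expand $\operatorname{ad}_K^{\,j}Z$ into nested commutators of $j+1$ terms. Each term is some $X_i$ or the indicator that some constraint is violated. Each nested commutator has norm at most $2^j$, and its coefficient has modulus at most one.

A nested commutator vanishes unless at least one term is a constraint and each term after the first shares a variable with an earlier one. In that case the distinct constraints form a connected set of some size $r\le j+1$, and every $X_i$ that occurs acts on one of their variables. Given this set, there are at most $(k+1)r$ choices for each term. Therefore
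$$\|\operatorname{ad}_K^{\,j}Z\|\le2^j\sum_{r=1}^{j+1}T_r\,\big((k+1)r\big)^{j+1}\le j!\,\Lambda^jN$$
for a constant $\Lambda=\Lambda(k,\alpha)$. The last step uses (12) and $(j+1)^{j+1}\le e^{j+1}(j+1)!$.

### 7.3 Proofs of Theorem 1 and the sparse case of Theorem 3

With $\mu=3/5$ we have
$$v+\frac{2v}{1-\mu}=6v=51\sqrt{a/k}.$$
Theorem A with $\varepsilon=\frac12\sqrt{a/k}$ now gives Theorem 1. Its last assertion follows from $52/\sqrt{3000}<0.95$.

If the instance is satisfiable, then $\max W=\bar U\ge wN$ with $w=0.99a$. For $ka\ge3000$ we have $v/w<0.16$. Theorem B gives Theorem 3 with $m_1=0.61$ and $m_2=0.83$. $\square$

## 8. The p-spin glass

### 8.1 Conditions (G), (P) and (C)

Fix $\sigma$. The variable $W(\sigma)$ is a centered Gaussian of variance at most $N$. The vector $(h_i(\sigma))_i$ is centered, Gaussian and exchangeable. Its empirical mean is $\bar h=pW(\sigma)/N$, and
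$$p_N:=\operatorname{Var}h_1-\operatorname{Cov}(h_1,h_2)=\frac{p!}{N^{p-1}}\binom{N-2}{p-1}\le p.$$
Hence $\sum_i(h_i-\bar h)^2$ has the law of $p_N\chi^2_{N-1}$.

For $x>1$ we have $\Pr(\chi_N^2\ge xN)\le e^{-N(x-1-\ln x)/2}$. At $x=3.7$ the rate exceeds $0.695>\ln2$. Also $1.2^2/2>\ln2$. A union bound shows that whp, for all $\sigma$,
$$|W(\sigma)|\le1.2N,\qquad\sum_i(h_i-\bar h)^2\le3.7pN.\tag{13}$$
Assume (13). Then (G) holds with $L^2=1.44p^2+3.7p$.

**Condition (P).** We claim that for every $v>0$ it holds with
$$\mu=\sqrt{\frac{3.7}{3.7+pv^2}}.\tag{14}$$
Put $R=pv+3.7/v$ and
$$f(h)=\frac{\mu^2+(1-h/R)_+^2}{2\mu}.$$
Let $x=(1-h/R)_+$ and $y=(1+h/R)_+$, so that $x+y\ge2$. By Cauchy–Schwarz,
$$(\mu^2+x^2)(y^2+\mu^2)\ge\mu^2(x+y)^2\ge4\mu^2.$$
Thus $f(h)f(-h)\ge1$.

If $W(\sigma)>vN$, then $\bar h>pv$, so $(R-h_i)_+^2\le\big(R-pv-(h_i-\bar h)\big)^2$. By (13),
$$\frac1N\sum_i(R-h_i)_+^2\le(R-pv)^2+3.7p=\mu^2R^2.$$
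Therefore $\sum_if(h_i(\sigma))\le\mu N$, and Lemma 4 proves the claim.

**Condition (C).** Say that an operator $O$ has bandwidth $\omega$ relative to a self-adjoint operator $S$ if it has no matrix elements between eigenspaces of $S$ whose eigenvalues differ by more than $\omega$. In that case
$$\|[S,O]\|\le\omega\|O\|.$$
This is Bernstein's inequality for bounded functions with frequencies in $[-\omega,\omega]$, applied to the matrix elements of $e^{itS}Oe^{-itS}$.

The operator $X$ has bandwidth $\omega=2L\sqrt N$ relative to $W$. The operator $W$ has bandwidth $2p\le\omega$ relative to $X$. Bandwidths add under multiplication. Since $\operatorname{ad}_K^{\,j-1}Z$ is a polynomial of degree $j$ in $X$ and $W$, it has bandwidth $j\omega$ relative to each of them. Thus
$$\|\operatorname{ad}_K^{\,j}Z\|\le j\omega\,\|\operatorname{ad}_K^{\,j-1}Z\|.$$
As $\|Z\|\le LN$, condition (C) holds with $\Lambda=2L^2\sqrt N$.

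### 8.2 Proof of Theorem 2

Take $v=\sqrt{3.7/p}$, so that $\mu=1/\sqrt2$ in (14). Then
$$v+\frac{2v}{1-\mu}=(5+2\sqrt2)\sqrt{\frac{3.7}p}<\frac{15.1}{\sqrt p}.$$
Apply Theorem A with $\varepsilon=0.9/\sqrt p$. $\square$

### 8.3 Proof of Theorem 3 for the p-spin glass

We need an explicit lower bound on the optimum. It follows from the standard second moment method.

**Lemma 5.** *For $p\ge32$, whp $\max W\ge1.15N$.*

*Proof.* Let $u=1.151$, and let $\mathcal Z$ count the $\sigma$ with $W(\sigma)\ge uN$. Then $\mathbb E\mathcal Z=2^Ne^{-u^2N/2+o(N)}$.

At overlap $q=\sigma\cdot\sigma'/N$, the covariance of $W(\sigma)$ and $W(\sigma')$ is $N(q^p+o(1))$, uniformly in $q$. There are at most $4^Ne^{-NI(q)}$ pairs with overlap $q$, where
$$I(q)=\sum_{j\ge1}\frac{q^{2j}}{2j(2j-1)}.$$
The Gaussian tail bound for $W(\sigma)+W(\sigma')$ gives
$$\frac{\mathbb E\mathcal Z^2}{(\mathbb E\mathcal Z)^2}\le\exp\Big(N\max_{|q|\le1}\Big[\frac{u^2|q|^p}{1+|q|^p}-I(q)\Big]+o(N)\Big).$$
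The first eight terms of the series give $I(q)\ge0.6628\,q^{16}$. On the other hand,
$$\frac{u^2|q|^p}{1+|q|^p}\le\frac{u^2}2|q|^{p/2}\le0.6625\,q^{16}.$$
Hence $\Pr(\max W\ge uN)\ge e^{-o(N)}$.

By Gaussian concentration, $\Pr(|\max W-\mathbb E\max W|>tN)\le2e^{-t^2N/2}$. So $\mathbb E\max W\ge(u-o(1))N$, and the same concentration bound gives the lemma. $\square$

Now take $v=1/2$ and $w=1.15$. For $p\ge32$, (14) gives
$$\mu\le\sqrt{3.7/11.7}<0.563,\qquad\text{while}\qquad1-v/w>0.565.$$
Theorem B with $\varepsilon=0.001$ gives Theorem 3. For large $p$, take $v=\varepsilon=p^{-1/4}$ instead. Then $m_1\to0$ and $m_2\to1$. $\square$

### 8.4 A classical rule that does better

Threshold algorithms are a known tool for such problems; see [25]. We include the short analysis needed for the comparison with Theorem 2. Let $t_p$ be the upper $1/(2p)$-quantile of the standard Gaussian, so that $t_p\sim\sqrt{2\ln p}$.

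**Proposition 6.** *Start from $(1,\dots,1)$ and simultaneously flip the $\lfloor N/(2p)\rfloor$ coordinates with the smallest local fields. Whp the resulting configuration $\hat\sigma$ satisfies*
$$W(\hat\sigma)\ge\frac{t_p}{e\sqrt p}\,N.$$

*Proof.* Let $z_i=h_i-\bar h$, evaluated at $(1,\dots,1)$. The vector $z$ has the law of $N$ independent centered Gaussians of variance $p_N$ with their empirical mean subtracted, and $p_N\to p$.

Fix $\sigma$ and put $q=N^{-1}\sum_i\sigma_i$. By symmetry and $\sum_i z_i=0$, the conditional expectation $\mathbb E[W(\sigma)\mid z]$ is a multiple of $\sum_i\sigma_iz_i$. The multiple is determined by
$$\operatorname{Cov}(W(\sigma),z_i-z_j)=(\sigma_i-\sigma_j)(pq^{p-1}+o(1)),\qquad\operatorname{Cov}\Big(\sum_l\sigma_lz_l,\,z_i-z_j\Big)=(\sigma_i-\sigma_j)p_N.$$
It equals $q^{p-1}+o(1)$. The conditional variance of $W(\sigma)$ is at most $N$.

The configuration $\hat\sigma$ is a function of $z$, and for it $q\to1-1/p$. Whp each flipped coordinate has $z_i\le-(t_p-o(1))\sqrt p$. Hence
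$$\sum_i\hat\sigma_iz_i=-2\sum_{i\text{ flipped}}z_i\ge(t_p-o(1))\frac N{\sqrt p}.$$
Since $(1-1/p)^{p-1}>1/e$, Chebyshev's inequality conditional on $z$ completes the proof. $\square$

## References

1. T. Kadowaki, H. Nishimori, *Quantum annealing in the transverse Ising model*, Phys. Rev. E 58 (1998).
2. E. Farhi, J. Goldstone, S. Gutmann, J. Lapan, A. Lundgren, D. Preda, *A quantum adiabatic evolution algorithm applied to random instances of an NP-complete problem*, Science 292 (2001).
3. T. Jörg, F. Krzakala, J. Kurchan, A. C. Maggs, *Simple glass models and their quantum annealing*, arXiv:0806.4144.
4. T. Jörg, F. Krzakala, G. Semerjian, F. Zamponi, *First-order transitions and the performance of quantum algorithms in random optimization problems*, arXiv:0911.3438.
5. A. P. Young, S. Knysh, V. N. Smelyanskiy, *First order phase transition in the quantum adiabatic algorithm*, arXiv:0910.1378.
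6. E. Farhi, D. Gosset, I. Hen, A. W. Sandvik, P. Shor, A. P. Young, F. Zamponi, *The performance of the quantum adiabatic algorithm on random instances of two optimization problems on regular hypergraphs*, arXiv:1208.3757.
7. V. Bapst, L. Foini, F. Krzakala, G. Semerjian, F. Zamponi, *The quantum adiabatic algorithm applied to random optimization problems: the quantum spin glass perspective*, arXiv:1210.0811.
8. W. van Dam, M. Mosca, U. Vazirani, *How powerful is adiabatic quantum computation?*, FOCS 2001.
9. E. Farhi, J. Goldstone, S. Gutmann, D. Nagaj, *How to make the quantum adiabatic algorithm fail*, Int. J. Quantum Inf. 6 (2008).
10. J. Adame, S. Warzel, *Exponential vanishing of the ground-state gap of the quantum random energy model via adiabatic quantum computing*, J. Math. Phys. 56 (2015).
11. C. Manai, S. Warzel, *Phase diagram of the quantum random energy model*, J. Stat. Phys. 180 (2020).
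12. C. Manai, S. Warzel, *Generalized random energy models in a transversal magnetic field: free energy and phase diagrams*, arXiv:2007.03290.
13. A. Kouraich, C. Manai, S. Warzel, *The quantum random energy model is the limit of quantum p-spin glasses*, arXiv:2505.02458.
14. E. Farhi, D. Gamarnik, S. Gutmann, *The quantum approximate optimization algorithm needs to see the whole graph: a typical case*, arXiv:2004.09002.
15. J. Basso, D. Gamarnik, S. Mei, L. Zhou, *Performance and limitations of the QAOA at constant levels on large sparse hypergraphs and spin glass models*, FOCS 2022.
16. A. Anshu, T. Metger, *Concentration bounds for quantum states and limitations on the QAOA from polynomial approximations*, Quantum 7 (2023).
17. A. Chen, N. Huang, K. Marwaha, *Local algorithms and the failure of log-depth quantum advantage on sparse random CSPs*, arXiv:2310.01563.
18. M. Goh, T. Müller, *The overlap gap property: separating quantum and quantum-inspired approximate optimization algorithms*, arXiv:2609.35131.
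19. D. Achlioptas, Y. Peres, *The threshold for random k-SAT is $2^k\log2-O(k)$*, J. Amer. Math. Soc. 17 (2004).
20. A. Coja-Oghlan, *A better algorithm for random k-SAT*, SIAM J. Comput. 39 (2010).
21. V. Bapst, G. Semerjian, *On quantum mean-field models and their quantum annealing*, arXiv:1203.6003.
22. A. Callison, M. Festenstein, J. Chen, L. Nita, V. Kendon, N. Chancellor, *An energetic perspective on rapid quenches in quantum annealing*, arXiv:2007.11599.
23. I. Arad, T. Kuwahara, Z. Landau, *Connecting global and local energy distributions in quantum spin models on a lattice*, J. Stat. Mech. (2016).
24. W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).
25. K. Marwaha, S. Hadfield, *Bounds on approximating Max kXOR with quantum and classical local algorithms*, Quantum 6 (2022).
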